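\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\bbr}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newcommand{\D}{\mathrm{D}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\vv}{\tfrac{|v|^2-5}{2}}
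\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[Boundary Layer and Leray Limit]{Boundary Layer and Leray Limit of the Boltzmann Equation with In-Flow Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard-sphere Boltzmann equation in a smooth bounded domain of $\R^3$, convex or not, with in-flow data that deviate from equilibrium at the order of the Knudsen number. We prove that DiPerna--Lions solutions converge strongly, on any finite time interval and along subsequences, to weak solutions of the incompressible Navier--Stokes--Fourier system. The limit has non-homogeneous Dirichlet data determined by the Milne problem, and the Milne solution describes the boundary layer. Neither the initial nor the boundary fluctuation is assumed small. For well-prepared initial data the limit is a Leray solution. The proof combines a boundary layer transported along exact characteristics, a renormalized modulated entropy, and a trace estimate in the layer.
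\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem Formulation}

Let $\Omega\subset\R^3$ be a bounded connected domain with smooth boundary and outward unit normal $n$. For $T>0$ and a Knudsen number $0<\e\ll1$, the density $F(t,x,v)$ of a hard-sphere gas solves
\begin{equation}\label{boltzmann}
\left\{\begin{array}{l}
\e\p_tF+v\cdot\nabla_xF=\e^{-1}Q(F,F)\ \ \text{in}\ \ (0,T)\times\Omega\times\R^3,\\[2pt]
F|_{t=0}=MG^0_\e,\qquad F=MG^{\rm in}_\e\ \ \text{on}\ \ (0,T)\times\Gamma^-.
\end{array}\right.
\end{equation}
Here $M=(2\pi)^{-3/2}\ue^{-|v|^2/2}$. The out-flow and in-flow boundaries $\Gamma^\pm=\{(x_0,v):x_0\in\p\Omega,\ \pm v\cdot n>0\}$ carry the measure $\mathrm{d}\gamma=|v\cdot n|M\ud v\ud S$.

For $\omega\in\mathbb{S}^2$ let $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$, and let $f_*,f',f'_*$ be the values of $f$ at $v_*,v',v_*'$. Put
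\[
\br{f}=\int_{\R^3}fM\ud v,\qquad \int_*f=\int_{\R^3}\int_{\mathbb{S}^2}f\,|(v-v_*)\cdot\omega|M_*\ud\omega\ud v_*,\qquad \bbr{f}=\Big\langle\int_*f\Big\rangle .
\]
With $F=MG$, the collision operator and its linearization are
\[
Q(F,F)=M\int_*J,\quad J=G'G'_*-GG_*,\qquad Lf=-\int_*\delta f,\quad \delta f=f'+f'_*-f-f_*.
\]
We write $\D=\e\p_t+v\cdot\nabla_x$, $h(G)=G\log G-G+1$ and $\mathscr{D}(G)=\frac14\bbr{J\,\delta(\log G)}$.

A \emph{renormalized solution} of \eqref{boltzmann} is a function $0\le G\in C([0,T];L^1(M\ud v\ud x))$, with a trace on $\Gamma^+$, having two properties. First, for every $\beta\in C^1$ with $\beta'$ compactly supported,
\begin{equation}\label{renormalized}
\D\beta(G)=\e^{-1}\beta'(G)\int_*J
\end{equation}
in the sense of distributions. The right side is integrable on bounded sets of velocities, and the traces of $\beta(G)$ are $\beta(G^0_\e)$, $\beta(G_\e^{\rm in})$ and $\beta(G|_{\Gamma^+})$. Second, for $0\le t\le T$,
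\begin{equation}\label{entropy}
\int_\Omega\br{h(G(t))}+\frac1\e\int_0^t\!\!\int_{\Gamma^+}h(G)\ud\gamma+\frac1{\e^2}\int_0^t\!\!\int_\Omega\mathscr{D}(G)\le\int_\Omega\br{h(G^0_\e)}+\frac1\e\int_0^t\!\!\int_{\Gamma^-}h(G^{\rm in}_\e)\ud\gamma .
\end{equation}
Such solutions exist for data of finite entropy. This is the in-flow version \cite[Section 2]{JZ} of the theorems of DiPerna--Lions \cite{DL} and Mischler \cite{Mi}.

Fix $b\in C^\infty([0,T]\times\p\Omega\times\R^3)$ such that $b$ and each of its derivatives grow at most polynomially in $v$. We assume that $G^0_\e,G_\e^{\rm in}\ge0$ and
\begin{equation}\label{data}
\int_\Omega\br{h(G^0_\e)}\le C_0\e^2,\qquad \nm{G^{\rm in}_\e-1-\e b}_{L^2((0,T)\times\Gamma^-)}\le C_0\e^{3/2}.
\end{equation}
Both $C_0$ and $b$ are arbitrary. Examples are $G^{\rm in}_\e=(1+\e b/2)^2$, and in-flow Maxwellians with density $1+\e\rho_w$, velocity $\e u_w$ and temperature $1+\e\theta_w$. Our aim is to describe $G$ as $\e\to0$, both in the interior and at distance $O(\e)$ from $\p\Omega$.

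\subsection{Background and Method}

\subsubsection{Boundary Layers}

Velocity-dependent in-flow data are not in local equilibrium, so they create a kinetic layer at leading order. The classical description of this layer is the flat Milne problem \cite{BLP,BCN,Sone}. Wu and Guo \cite{WG} showed that its singularity at the grazing set breaks the classical $L^\infty$ expansion in curved domains. For neutron transport, Wu \cite{Wu} obtained the $L^\infty$ limit in planar convex domains by a geometric correction and a decomposition of the boundary data. Guo and Wu \cite{GW} obtained the $L^2$ limit in non-convex domains, and Ouyang and Wu \cite{OW2} recently treated polygons.

These equations are linear models for \eqref{boltzmann}. For the Boltzmann equation itself, limits with in-flow layers were proved in the disk \cite{Wu16} and, in $L^2$, in general smooth domains \cite{OW}. Both works require small fluctuations.

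\subsubsection{Large Data}

For large fluctuations the natural statement is the convergence of renormalized solutions to Leray solutions. This program of Bardos, Golse and Levermore \cite{BGL} was completed without boundary by Golse and Saint-Raymond \cite{GS04,GS09}; see also \cite{LM}. Walls at rest and at constant temperature are treated in \cite{MS,SR,JM}.

The closest earlier work is that of Jiang and Zhang \cite{JZ}. They prove the limit for \eqref{boltzmann} when the in-flow entropy is $O(\e^3)$. This corresponds to $b=0$, with no layer at leading order and homogeneous Dirichlet data. They leave the non-homogeneous case open because the uniform entropy bound is lost: for $b\ne0$, the right side of \eqref{entropy} is of order $\e$ instead of $\e^2$. This loss is real, since the layer produces that much entropy (Remark \ref{production}).

One would like to modulate the entropy, as in \cite{Yau,SR}. But renormalized solutions are not known to conserve energy locally, and they cannot be tested directly against a boundary layer. In the related problem of a non-isothermal wall, Bodineau, Gallagher and Saint-Raymond \cite{BGS} point out the first obstruction and raise the question of a renormalized modulated entropy.

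\subsubsection{Main Methods}

The proof has four main ingredients.
\begin{itemize}
\item {\bf Boundary Layer along Exact Characteristics.} We insert into $\Omega$ only the gain term of the flat Milne solution, which is H\"older continuous, and transport it along straight lines. No derivative is taken at the grazing set, and convexity plays no role. Working with the averaged quantity is in the spirit of \cite{DV}.
\item {\bf Renormalized Modulated Entropy.} We renormalize only the cross term between $G$ and the approximate solution. The divergent contributions of the layer then complete a square.
\item {\bf Trace Estimate.} What remains is the square of the remainder in the layer, with a factor $\e^{-1}$. We bound it using the out-flow entropy. Grazing velocities are controlled through their collisions with non-grazing ones.
\item {\bf Acoustic Waves.} The remainder has a small trace on all of $\Gamma^+\cup\Gamma^-$. Its extension by zero therefore almost solves the acoustic system in $\R^3$, and the Huygens principle removes the sound waves. Dispersion is used in a similar way for whole-space flows in \cite{DG}.
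\end{itemize}
From Golse and Saint-Raymond \cite{GS02,GS09} we take the square-root fluctuation, the velocity truncation, the relaxation estimate, and the passage from integrability in $v$ to equi-integrability in $x$. We prove the versions that we need.

\subsection{Main Theorem}

Lemma \ref{matching} shows that there are unique smooth functions $P(t)$, $u_b(t,x_0)$, $\theta_b(t,x_0)$ with $\int_{\p\Omega}u_b\cdot n=0$ for which the Milne problem
\begin{equation}\label{milne}
\left\{\begin{array}{l}
-(v\cdot n)\p_\eta\Phi+L\Phi=0\ \ \text{for}\ \ \eta>0,\\[2pt]
\Phi|_{\eta=0}=b-g_b\ \ \text{for}\ \ v\cdot n<0,\qquad g_b:=P+u_b\cdot v+\theta_b\vv,
\end{array}\right.
\end{equation}
has a solution $\Phi(t,x_0,\eta,v)$ decaying exponentially in $\eta$. They depend linearly on $b$. In general $u_b\cdot n\neq0$.

Let $A=v\otimes v-\frac13|v|^2I$ and $B=v\vv$, and set $\gamma_1=\frac1{10}\br{A:L^{-1}A}$ and $\gamma_2=\frac2{15}\br{B\cdot L^{-1}B}$. The limit system is
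\begin{equation}\label{nsf}
\left\{\begin{array}{l}
\p_tu+u\cdot\nabla u+\nabla\mathfrak{p}=\gamma_1\Delta u,\qquad\nabla\cdot u=0,\\[2pt]
\p_t\theta+u\cdot\nabla\theta=\gamma_2\Delta\theta+\frac25P'(t),\\[2pt]
u=u_b,\quad\theta=\theta_b\ \ \text{on}\ \ \p\Omega.
\end{array}\right.
\end{equation}
A \emph{lift} is a pair $(U,\Theta)\in C^1([0,T]\times\overline\Omega)$ with $\nabla\cdot U=0$ and $(U,\Theta)=(u_b,\theta_b)$ on $\p\Omega$. Lifts exist, for instance by solving the Stokes and Laplace problems at each time. The test functions for \eqref{nsf} are
\begin{equation}\label{test}
\xi=\Psi\cdot v+\psi\vv,\qquad\Psi,\psi\in C_c^\infty([0,T)\times\Omega),\quad\nabla\cdot\Psi=0 .
\end{equation}
A \emph{weak solution with datum $g^0$} is a pair $(u,\theta)\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ with $\nabla\cdot u=0$ and boundary values $(u_b,\theta_b)$ such that, for all such $\xi$,
\begin{equation}\label{weak}
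\int_0^T\!\!\!\int_\Omega\Big(u\cdot\p_t\Psi+(u\otimes u-\gamma_1\nabla u):\nabla\Psi+(\tfrac52\theta-P)\p_t\psi+\tfrac52(\theta u-\gamma_2\nabla\theta)\cdot\nabla\psi\Big)=-\int_\Omega\br{g^0\xi(0)} .
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{data} and let $G_\e$ be any renormalized solutions of \eqref{boltzmann}. Put $f_\e=(G_\e-1)/\e$ and $g_\e=2(\sqrt{G_\e}-1)/\e$.

{\rm(i) Interior limit.} Every sequence $\e\to0$ has a subsequence along which $g_\e(0)\rightharpoonup g^0$ in $L^2(M\ud v\ud x)$ and
\[
g_\e\to\bar g\ \ \text{in}\ L^2(M\ud v\ud x\ud t),\qquad f_\e\to\bar g\ \ \text{in}\ L^1((1+|v|^2)M\ud v\ud x\ud t).
\]
Here $\bar g=P+u\cdot v+\theta\vv$, and $(u,\theta)$ is a weak solution of \eqref{nsf} with datum $g^0$.

{\rm(ii) Boundary layer.} For every $R>0$, without extraction of a subsequence,
\begin{gather}
\lim_{\e\to0}\int_0^T\!\!\!\int_{\p\Omega}\int_0^R\big\langle|f_\e(t,x_0-\e\eta n)-g_b(t,x_0)-\Phi(t,x_0,\eta)|\big\rangle\ud\eta\ud S\ud t=0,\label{profile}\\
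\nm{g_\e-g_b-\Phi|_{\eta=0}}_{L^2((0,T)\times\Gamma^+)}\le C\e^{1/2}.\label{outflow}
\end{gather}

{\rm(iii) Leray solutions.} Suppose also that the $L^2$ norm in \eqref{data} is $o(\e^{3/2})$, and that the initial data are well prepared:
\begin{gather*}
g^0=P(0)+u^0\cdot v+\theta^0\vv,\qquad\nabla\cdot u^0=0,\qquad u^0\cdot n=u_b(0)\cdot n,\\
\e^{-2}\int_\Omega\br{h(G_\e^0)}\to\frac12\int_\Omega\br{(g^0)^2}.
\end{gather*}
Then for every lift and almost every $t$, the functions $w=u-U$ and $\vartheta=\theta-\Theta$ satisfy
\begin{align}\label{leray}
&\int_\Omega\big(\tfrac12|w|^2+\tfrac54\vartheta^2\big)(t)+\int_0^t\!\!\int_\Omega\big(\gamma_1\nabla u:\nabla w+\tfrac52\gamma_2\nabla\theta\cdot\nabla\vartheta\big)\\
&\quad+\int_0^t\!\!\int_\Omega\Big(w\cdot(\p_tU+u\cdot\nabla U)+\tfrac52\vartheta\big(\p_t\Theta+u\cdot\nabla\Theta-\tfrac25P'\big)\Big)\le\int_\Omega\big(\tfrac12|u^0-U(0)|^2+\tfrac54|\theta^0-\Theta(0)|^2\big).\nonumber
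\end{align}
In particular, if \eqref{nsf} has a solution in $C^2([0,T]\times\overline\Omega)$ with initial value $(u^0,\theta^0)$, then $(u,\theta)$ is that solution.
\end{theorem}

\begin{remark}
Parts (i) and (ii) need no compatibility between the initial and the boundary data. The convergence is in integral norms, as it must be for data that only have finite entropy. We obtain no rate in the interior.
\end{remark}

\subsection{Notation and Paper Structure}

Constants may depend on $\Omega$, $T$, $b$, $C_0$ and the chosen lift, but not on $\e$, which is always small enough. The relations $\ls$, $\simeq$ and $O(\cdot)$ refer to such constants. The norms $\nm{f}=\br{f^2}^{1/2}$ and $\nm{f}_\mu=\bbr{f^2}^{1/2}$ involve only the velocity variables. We write $\Sigma f=f+f_*+f'+f'_*$, $\iint_t=\int_0^t\int_\Omega$ and $\iint=\iint_T$. We also fix
\[
\Lambda=|\log\e|,\qquad\lambda=\e^{-1/100},\qquad W(v)=\exp(10^{-4}|v|^2),\qquad\sigma=\tfrac{199}{200}.
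\]

We use the standard trace theory for $\D$; see \cite{Mi} and \cite[Section 2]{JZ}. Bounded functions $f$ that vanish for large $|v|$ and satisfy $\D f\in L^1$ have traces, obey the chain and product rules, and satisfy Green's formula
\begin{equation}\label{green}
\e\Big[\int_\Omega\br{f}\Big]_{t_0}^{t_1}+\int_{t_0}^{t_1}\!\Big(\int_{\Gamma^+}f\ud\gamma-\int_{\Gamma^-}f\ud\gamma\Big)=\int_{t_0}^{t_1}\!\!\int_\Omega\br{\D f}.
\end{equation}

Section 2 constructs the boundary data and the layer. Section 3 proves the uniform remainder estimate, and Section 4 deduces strong compactness. Section 5 identifies the limit and proves Theorem \ref{main}.

\section{Asymptotic Analysis}

\subsection{Linearized Operator}

The following facts on hard spheres are classical \cite[Chapter 7]{CIP}. We have $L=\nu-K$, where $\nu(v)=\int_*1\simeq1+|v|$ and $K$ is compact on $L^2(M\ud v)$. The operator $L$ is self-adjoint and commutes with rotations. Its kernel is spanned by $1,v,|v|^2$, and $\PP$ denotes the orthogonal projection onto it. Moreover,
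\begin{equation}\label{form}
\br{fL\psi}=\tfrac14\bbr{\delta f\,\delta\psi},\qquad\nm{\nu L^{-1}f}\ls\nm{f}\ \ \text{if}\ \ \PP f=0 .
\end{equation}
The measure in $\bbr{\cdot}$ is invariant under $v\leftrightarrow v_*$ and under $(v,v_*)\leftrightarrow(v',v_*')$. These symmetries, Cauchy--Schwarz and $|v-v_*|\ls\nu\nu_*$ give
\begin{equation}\label{bilinear}
\bbr{|f\tilde f_*|\,|\delta\psi|}\ls\nm{f}\,\nm{\tilde f}\,\nm{\nu\psi}.
\end{equation}

With respect to $\mathrm{d}v_*$, the kernel of $K$ is $k_2-k_1$, where
\[
k_1=c_1|v-v_*|M_*,\qquad k_2=\frac{c_2}{|v-v_*|}\ue^{-(v_*\cdot\hat e)^2/2},\qquad\hat e=\frac{v-v_*}{|v-v_*|}.
\]
Note that $|v_*|^2-|v|^2=(v_*\cdot\hat e)^2-(v\cdot\hat e)^2$ and $|v-v_*|^2\le2(v\cdot\hat e)^2+2(v_*\cdot\hat e)^2$. Hence, for $0<\alpha\le\frac14$,
\begin{equation}\label{kernel}
(k_1+k_2)\ue^{\alpha|v_*|^2}\le C_\alpha\ue^{\alpha|v|^2}\frac{\ue^{-\alpha|v-v_*|^2/4}}{|v-v_*|},\qquad|\nabla_vk_i|\ls\frac{1+|v_*|^2}{|v-v_*|}k_i .
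\end{equation}
For any unit vector $e$, integration first over the planes orthogonal to $e$ gives
\begin{equation}\label{strip}
\int_{\R^3}(k_1+k_2)\ue^{\alpha|v_*|^2}\big(1+|v_*\cdot e|^{-\sigma}\big)\ud v_*\le C_\alpha\ue^{\alpha|v|^2}.
\end{equation}

\subsection{Well-Posedness and Regularity of Milne Problem}

For a unit vector $e$, consider
\begin{equation}\label{flat}
(v\cdot e)\p_\eta\phi+L\phi=0,\qquad\phi|_{\eta=0}=f_0\ \ \text{for}\ \ v\cdot e>0,\qquad\br{(v\cdot e)\phi}=j.
\end{equation}

\begin{theorem}[Bardos--Caflisch--Nicolaenko \cite{BCN}]\label{bcn}
There is $\gamma_0>0$ with the following property. For $j\in\R$ and $\br{\nu f_0^2\id_{v\cdot e>0}}<\infty$, problem \eqref{flat} has a unique solution $\phi=\phi_\infty+\Phi$ with $\phi_\infty\in\ker L$ independent of $\eta$ and $\ue^{\gamma_0\eta}\Phi\in L^2(M\ud v\ud\eta)$. It satisfies
\[
\nm{\phi_\infty}^2+\int_0^\infty\ue^{2\gamma_0\eta}\nm{\Phi}^2\ud\eta\ls j^2+\br{\nu f_0^2\id_{v\cdot e>0}}.
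\]
\end{theorem}

Fix $0<K_1\le\gamma_0$ with $2K_1|v|\le\nu(v)$. Pointwise bounds of the following type go back to \cite{GP}.

\begin{lemma}\label{pointwise}
Let $0<\alpha\le\frac18$, $|j|\le1$ and $|f_0|\le\ue^{\alpha|v|^2}$. Then $\Phi$ and $S=K\Phi$ satisfy
\[
|\Phi|+|S|\le C_\alpha\ue^{\alpha|v|^2-K_1\eta},\qquad|\nabla_vS|+\frac{|S(\eta,v)-S(\eta',v)|}{|\eta-\eta'|^\sigma}\le C_\alpha\ue^{2\alpha|v|^2}.
\]
\end{lemma}

\begin{proof}
Let $\tau_0=\eta/(v\cdot e)$ if $v\cdot e>0$, and $\tau_0=\infty$ otherwise. Then
\begin{equation}\label{duhamel}
\Phi(\eta,v)=\ue^{-\nu\tau_0}(f_0-\phi_\infty)(v)+\int_0^{\tau_0}\ue^{-\nu\tau}S(\eta-\tau v\cdot e,v)\ud\tau .
\end{equation}
The choice of $K_1$ gives $\ue^{-\nu\tau_0}\le\ue^{-K_1\eta}$ and $\ue^{-\nu\tau-K_1(\eta-\tau v\cdot e)}\le\ue^{-\nu\tau/2-K_1\eta}$.

\step{Step 1: A first bound.}
By \eqref{kernel} with exponent $\frac14$ and Cauchy--Schwarz, $|S|\ls\ue^{|v|^2/4}\nm{\Phi(\eta)}$. Cauchy--Schwarz in $\tau$ and Theorem \ref{bcn} then give $|\Phi|\ls(1+|v\cdot e|^{-1/2})\ue^{|v|^2/4-K_1\eta}$. By \eqref{strip} we get $|S|\ls\ue^{|v|^2/4-K_1\eta}$, and by \eqref{duhamel} the same bound holds for $\Phi$.

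\step{Step 2: Improvement of the weight.}
For $\kappa>0$ let $W_\kappa=\ue^{\alpha|v|^2}+\kappa\ue^{|v|^2/4}$. The quantity $m_\kappa=\sup\ue^{K_1\eta}|\Phi|/W_\kappa$ is finite. By \eqref{strip} and \eqref{duhamel},
\[
\ue^{K_1\eta}|\Phi|/W_\kappa\le C_\alpha+C_\alpha m_\kappa/\nu(v).
\]
Use this where $\nu\ge2C_\alpha$, and use Step 1 on the remaining bounded set of velocities. This bounds $m_\kappa$ independently of $\kappa$. Let $\kappa\to0$. The bound on $S$ follows from \eqref{strip}.

\step{Step 3: Regularity.}
The gradient bound follows from \eqref{kernel}. The equation gives $|v\cdot e|\,|\p_\eta\Phi|\le C_\alpha\ue^{2\alpha|v|^2}$, so
\[
|\Phi(\eta,v)-\Phi(\eta',v)|\le C_\alpha\ue^{2\alpha|v|^2}|\eta-\eta'|^\sigma|v\cdot e|^{-\sigma}.
\]
Now apply \eqref{strip}.
\end{proof}

\subsection{Matching Procedure}

\begin{lemma}\label{matching}
There is a unique triple $(P,u_b,\theta_b)$, with $P$ independent of $x_0$ and $\int_{\p\Omega}u_b\cdot n=0$, for which \eqref{milne} has a solution with $\ue^{\gamma_0\eta}\Phi\in L^2(M\ud v\ud\eta)$. The triple is smooth, and $S=K\Phi$ satisfies
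\begin{gather}
|\Phi|+|S|+|\p_tS|\ls W^{1/2}\ue^{-K_1\eta},\label{decay}\\
|S(t,x_0,\eta,v)-S(t,x_0',\eta',v)|\ls W^{1/2}\big(|x_0-x_0'|+|\eta-\eta'|^\sigma\big).\label{holder}
\end{gather}
\end{lemma}

\begin{proof}
Take $e=-n(x_0)$. Let $\phi^0$ solve \eqref{flat} with $(f_0,j)=(b,0)$, and let $\phi^1$ solve it with $(f_0,j)=(0,1)$. Write $\phi^i_\infty=P^i+u^i\cdot v+\theta^i\vv$. The flux is conserved, so $u^0\cdot e=0$ and $u^1\cdot e=1$. By uniqueness, \eqref{milne} is solvable exactly when $g_b=\phi_\infty^0+j\phi^1_\infty$, and then $j=-u_b\cdot n$.

The function $\br{(v\cdot e)(\phi^1)^2}$ is non-increasing in $\eta$, because $L\ge0$. It is negative at $\eta=0$, since $\phi^1$ vanishes there for $v\cdot e>0$ and has flux one. Its limit at infinity is $2P^1$. Hence $P^1<0$, and $P^1$ is a universal constant by rotation invariance. The conditions $P=P^0+jP^1$ and $\int_{\p\Omega}j=0$ therefore have the unique solution
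\[
P(t)=\frac1{|\p\Omega|}\int_{\p\Omega}P^0(t,x_0)\ud S,\qquad u_b\cdot n=\frac{P-P^0}{|P^1|}.
\]

On a boundary chart choose smooth rotations $O(x_0)$ with $O(x_0)e_1=-n(x_0)$. The substitution $v\mapsto O(x_0)v$ reduces \eqref{flat} to the case $e=e_1$. The rotated data depend smoothly on $(t,x_0)$ in the norm $\sup\ue^{-\alpha|v|^2}|\cdot|$, for every $\alpha>0$. By linearity the triple is smooth, and Lemma \ref{pointwise} applies to the $(t,x_0)$-derivatives of the rotated solution. Rotating back costs one $v$-derivative of $S$ and a factor $|v|$. Choosing $\alpha$ small gives \eqref{decay} and \eqref{holder}.
\end{proof}

\subsection{Boundary Layer along Exact Characteristics}

Choose $d_0>0$ such that the signed distance to $\p\Omega$ and the nearest boundary point $\hat x$ are smooth functions of $x$ within distance $2d_0$ of $\p\Omega$. Let $d\in C^\infty(\overline\Omega)$ equal ${\rm dist}(x,\p\Omega)$ where this is less than $d_0$, with $d_0\le d\le{\rm dist}(x,\p\Omega)$ elsewhere. Put
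\[
\zeta(x)=\ue^{-K_0d(x)/\e},\qquad K_0=K_1/500,\qquad\text{so that}\quad\int_\Omega\zeta\ls\e .
\]
Let $\Phi^\sharp=\id_{d<d_0}\Phi(t,\hat x,d/\e,v)$ and $S^\sharp=K\Phi^\sharp$. With $\tau_b=\inf\{\tau>0:x-\e\tau v\notin\Omega\}$, define the boundary layer by
\begin{equation}\label{layer}
\varphi^B(t,x,v)=\ue^{-\nu\tau_b}(b-g_b)(t,x-\e\tau_bv,v)+\int_0^{\tau_b}\ue^{-\nu\tau}S^\sharp(t,x-\e\tau v,v)\ud\tau .
\end{equation}
Thus $\e v\cdot\nabla_x\varphi^B+\nu\varphi^B=S^\sharp$ in $\Omega$, and $\varphi^B=b-g_b$ on $\Gamma^-$.

\begin{lemma}\label{layer lemma}
We have
\begin{equation}\label{residual}
|\varphi^B|+|\p_t\varphi^B|\ls\zeta W,\qquad|\e v\cdot\nabla_x\varphi^B+L\varphi^B|\ls\e\lambda\zeta W.
\end{equation}
For $d<d_0$, and also on $\Gamma^+$,
\begin{equation}\label{compare}
|\varphi^B-\Phi^\sharp|\ls\e\lambda\zeta W\big(1+|v\cdot\nabla d|^{-\sigma}\big).
\end{equation}
\end{lemma}

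\begin{proof}
Let $\eta=d(x)/\e$. The distance is $1$-Lipschitz and $2K_1|v|\le\nu$, so \eqref{decay} gives
\begin{equation}\label{trivial}
|\varphi^B|+|\p_t\varphi^B|+|\Phi^\sharp|\ls W^{1/2}\ue^{-K_1\eta}.
\end{equation}
If $\eta\ge\Lambda^2$ or $|v|\ge\Lambda$, the right side is $O(\e\zeta W)$.

Assume now that $\eta\le\Lambda^2$ and $|v|\le\Lambda$, and let $e=\nabla d(x)$. For $0\le\tau\le\Lambda^2$, let $\e\eta(\tau)$ be the signed distance of $x-\e\tau v$ to $\p\Omega$. By Taylor's formula, with $\Delta=C\e\Lambda^6$,
\[
|\eta(\tau)-(\eta-\tau v\cdot e)|\le\Delta,\qquad|\eta'(\tau)+v\cdot e|\le\Delta,
\]
and the boundary point nearest to $x-\e\tau v$ lies within $\Delta$ of $\hat x$. We claim that
\begin{equation}\label{claim}
|\varphi^B-\Phi^\sharp|\ls W^{1/2}\Delta^\sigma\big(1+|v\cdot e|^{-\sigma}\big).
\end{equation}
For $|v\cdot e|\le\Delta$ this follows from \eqref{trivial}.

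For $|v\cdot e|>\Delta$, compare \eqref{layer} with \eqref{duhamel}. Replacing $\tau_b$ and $\tau_0$ by their minima with $\Lambda^2$ costs $O(\e W^{1/2})$. If $v\cdot e<-\Delta$, then $\eta(\tau)$ increases and both truncated times equal $\Lambda^2$. If $v\cdot e>\Delta$, they differ by at most $\Delta/(v\cdot e)$. On the common interval the integrands differ by $O(\ue^{-\nu\tau}W^{1/2}\Delta^\sigma)$, by \eqref{holder}. The remaining interval and the two boundary terms contribute $O(W^{1/2}(\Delta+\Delta/|v\cdot e|))$. This proves \eqref{claim}.

Take the geometric mean of \eqref{trivial} and \eqref{claim} with exponents $\frac1{500}$ and $\frac{499}{500}$. Since $\frac{499}{500}\sigma>\frac{99}{100}$, we obtain \eqref{compare}. Finally, $\e v\cdot\nabla_x\varphi^B+L\varphi^B=K(\Phi^\sharp-\varphi^B)$, so \eqref{strip} completes the proof of \eqref{residual}.
\end{proof}

\section{Remainder Estimate}

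From now on we drop the subscript $\e$ from $G_\e$ and $g_\e$.

\subsection{Approximate Solution and Renormalized Remainder}

Fix a lift $(U,\Theta)$ and define
\[
\varphi^I=P+U\cdot v+\Theta\vv,\qquad\chi=\id_{|v|^2\le100\Lambda},\qquad\varphi=\chi(\varphi^I+\varphi^B),\qquad G^a=\ue^{\e\varphi}.
\]
Then $\varphi=\chi b$ on $\Gamma^-$, and $v\cdot\nabla_x\varphi^I=A:\nabla U+B\cdot\nabla\Theta$ is orthogonal to $\ker L$. On the support of $\chi$ we have $W\le\lambda$, and every polynomial in $v$ is $O(\lambda)$. In particular $|\varphi|\ls\chi W\le\lambda$.

Let $\T=\{|v|^2+|v_*|^2>100\Lambda\}$. Errors caused by the truncation, which we call \emph{tails}, are controlled by
\begin{equation}\label{tail}
\nm{(1-\chi)\ue^{|v|^2/8}}+\nm{\id_\T\ue^{(|v|^2+|v_*|^2)/8}}_\mu\ls\e^{10}.
\end{equation}
The weight $WW_*$ is invariant under collisions. Outside $\T$ it is at most $\lambda$, and there $\delta\varphi=\delta\varphi^B$. Hence
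\begin{equation}\label{dphi}
|\delta\varphi|\ls\min\{\lambda,(\zeta+\id_\T)WW_*\}.
\end{equation}
By \eqref{residual} and \eqref{tail},
\begin{equation}\label{Dphi}
\D\varphi=\chi\D\varphi^I-\e^{-1}L\varphi+\e(\RR_1+\RR_2),\qquad|\RR_1|\ls\e^{-1}\lambda^2\zeta,\quad\nm{\RR_2}\ls\e^8 .
\end{equation}
Here $\RR_1=\chi\p_t\varphi^B+\e^{-2}\chi(\e v\cdot\nabla_x\varphi^B+L\varphi^B)$, and $\RR_2=\e^{-2}(L\varphi-\chi L\varphi^B)$ is a tail.

Fix $\beta\in C^1$ with $\beta(G)=G-1$ on $[0,2]$, $0\le\beta'\le1$, and $\beta'=0$ on $[3,\infty)$. Define
\[
s=\sqrt G,\qquad g=\frac{2(s-1)}\e,\qquad z=\frac{\beta(G)}\e,\qquad r=z-\frac{G^a-1}\e,\qquad y=\frac s\e\id_{G>2}.
\]
The function $r$ is the \emph{remainder}. Considering $G\le2$ and $G>2$ separately, we find
\begin{equation}\label{elementary}
\begin{gathered}
|z|+|r|\ls\e^{-1},\qquad|z|+y\ls|g|,\qquad|z-g|\ls\e|g||z|,\qquad|\beta'(G)s-1|\ls\e|z|,\\
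r=z-\varphi-\tfrac\e2\varphi^2+O(\e^2|\varphi|^3),\qquad\e|r|\gtrsim1\ \ \text{if}\ \ G\notin[\tfrac12,2].
\end{gathered}
\end{equation}

The \emph{renormalized modulated entropy} is
\[
\hh=\e^{-2}\big(h(G)-\e\varphi\beta(G)+G^a-1-\e\varphi\big).
\]
For $G\le2$ it equals $\e^{-2}G^ah(G/G^a)\simeq r^2$. For $G>2$ it is comparable to $\e^{-2}h(G)$, because $\e\varphi$ is small. Therefore
\begin{equation}\label{coercive}
r^2+y^2\ls\hh\ls\e^{-2}(G-G^a)^2,\qquad g^2\ls\e^{-2}h(G)+\varphi^2\simeq\hh+\varphi^2 .
\end{equation}

For collisions put $p=s's_*'-ss_*$ and $\varsigma=\frac12(s's'_*+ss_*)$. Then $J=2p\varsigma=p^2+2pss_*$ and $\mathscr{D}(G)\ge\nm{p}_\mu^2$. Let $s^a,p^a,\varsigma^a,J^a$ be the same quantities formed from $G^a$. Define $\ell$ and $q$ by
\begin{equation}\label{q}
p^a=\tfrac\e2\ell,\qquad p=\tfrac\e2(\ell+\e q).
\end{equation}
Both are even under $v\leftrightarrow v_*$ and odd under $(v,v_*)\leftrightarrow(v',v_*')$. Since $p^a=2\varsigma^a\tanh(\e\,\delta\varphi/4)$,
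\begin{equation}\label{ell}
\ell=\varsigma^a\delta\varphi+O(\e^2|\delta\varphi|^3)=\delta\varphi\,(1+O(\e\lambda)).
\end{equation}

We shall estimate the quantities
\[
E(t)=\int_\Omega\br{\hh},\qquad\mathcal{I}(t)=\iint_t\nm{q}_\mu^2+\frac1\e\int_0^t\!\!\int_{\Gamma^+}\hh\ud\gamma,\qquad\A(t)=1+\sup_{[0,t]}E+\mathcal{I}(t).
\]
They are finite for each $\e$ by \eqref{entropy}. By \eqref{data}, \eqref{coercive} and \eqref{tail},
\begin{equation}\label{initial}
E(0)\ls1,\qquad I_-:=\frac1\e\int_0^T\!\!\!\int_{\Gamma^-}\hh\ud\gamma\ls\e+\e^{-3}\nm{G^{\rm in}_\e-1-\e b}^2_{L^2((0,T)\times\Gamma^-)}\ls1 .
\end{equation}
Finally, let $N(t,x)=1+\br{\hh}+\nm{q}_\mu+\zeta/\e$. Then
\begin{equation}\label{N}
\iint_tN\ls1+\int_0^tE+\mathcal{I}(t)^{1/2}\ls\A(t).
\end{equation}

\subsection{Moment and Flux Estimates}

The estimates of this subsection are pointwise in $(t,x)$.

\begin{lemma}\label{moments}
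For every weight $\rho(v)\ge0$,
\[
\nm{g-\PP g}\ls\e N,\qquad\br{(1+|v|^2)g^2}\ls N,\qquad\br{\rho(z^2+r^2)}\ls\br{\rho^4}^{1/4}N .
\]
\end{lemma}

\begin{proof}
By \eqref{coercive}, $\nm{g}^2\ls1+\br{\hh}$. Expanding $p$ in \eqref{q} gives
\begin{equation}\label{dg}
\delta g=\ell+\e q-\tfrac\e2(g'g'_*-gg_*).
\end{equation}
Let $\PP f=0$ and $\psi=L^{-1}f$. By \eqref{form}, \eqref{bilinear} and \eqref{dphi},
\[
|\br{gf}|=\tfrac14|\bbr{\delta g\,\delta\psi}|\ls\big(\nm{\ell}_\mu+\e\nm{q}_\mu+\e\nm{g}^2\big)\nm{f}\ls\e N\nm{f}.
\]
This is the first bound.

Next suppose that $|f|\ls\min\{|g|,\e^{-1}\ue^{|v|^2/16}\}$. Then
\[
\br{\rho f^2}\ls\br{\rho|g||\PP g|}+\e^{-1}\br{\rho\,\ue^{|v|^2/16}|g-\PP g|}\ls\br{\rho^4}^{1/4}N .
\]
This applies to $f=z$, and $|r|\ls|z|+W$ gives the third bound. It also applies to $g$ restricted to the set $G\le3\ue^{|v|^2/8}$. Outside that set, $(1+|v|^2)g^2\ls\e^{-2}G\log G\ls\hh$. This gives the second bound.
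\end{proof}

\begin{lemma}\label{flux}
Let $A_0$ be a component of $A$ or $B$, and let $\hat A_0=L^{-1}A_0$. Then
\[
\e^{-1}\br{\chi(z-\varphi)A_0}=\tfrac14\bbr{q\,\delta\hat A_0}+\mathcal{N}+O(\lambda\zeta+\e),\qquad\mathcal{N}:=\tfrac14\bbr{gg_*\delta\hat A_0}+\e^{-1}\br{(z-g)A_0},
\]
and each term on the right is $O(N)$.
\end{lemma}

\begin{proof}
Removing $\chi$ produces a tail. Write $z-\varphi=(z-g)+(g-\varphi)$ and use $\br{(g-\varphi)A_0}=\frac14\bbr{(\delta g-\delta\varphi)\delta\hat A_0}$. The identity follows from \eqref{dg}, \eqref{ell} and \eqref{dphi}. The bounds follow from \eqref{bilinear}, from $\e^{-1}\br{|z-g||A_0|}\ls\nm{g}\nm{zA_0}$, and from Lemma \ref{moments}.
\end{proof}

\subsection{Trace Estimate in the Layer}

We first derive the equation for $r$.

\begin{lemma}\label{equation}
On the support of $\chi$,
\begin{equation}\label{Dr}
\D r=\beta'(G)s\int_*qs_*-G^a\D\varphi^I+f_1,\qquad|f_1|\ls\lambda^3\zeta(1+|r|+\nm{g})+\e^2\int_*q^2+f_2,
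\end{equation}
where $\nm{f_2}\ls\e^8N^{1/2}$.
\end{lemma}

\begin{proof}
By \eqref{renormalized}, $\D r=\e^{-2}\beta'(G)\int_*J-G^a\D\varphi$. Insert $\e^{-2}J=\e^{-1}(\ell+\e q)ss_*+\frac14(\ell+\e q)^2$ and \eqref{Dphi}. This gives the identity with
\[
f_1=\e^{-1}\int_*\big(\beta'(G)ss_*\ell-G^a\delta\varphi\big)+\tfrac14\beta'(G)\int_*(\ell+\e q)^2-\e G^a(\RR_1+\RR_2).
\]
The factor $\beta'(G)s$ is bounded and $s_*=1+\e g_*/2$. By \eqref{elementary} and \eqref{ell}, the first two terms are therefore bounded by
\[
C\int_*|\delta\varphi|(\lambda+|r|+|g_*|)+C\e^2\int_*q^2 .
\]
Outside $\T$ use $|\delta\varphi|\ls\lambda\zeta$, $\int_*|g_*|\ls\nu\nm{g}$ and $\nu\ls\lambda$. The contribution of $\T$ and the term $\RR_2$ make up $f_2$.
\end{proof}

In the layer we must control both $r^2$ and a large multiple of $|r|$. One function does both:
\[
H(r)=r^2+\lambda^5\big(\sqrt{1+r^2}-1\big).
\]
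It is even, increasing in $|r|$, and satisfies $H(2r)\le4H(r)$. In the range $|r|\ls\e^{-1}$,
\begin{equation}\label{H}
r^2+\lambda^2|r|\ls H(r)+\lambda^{-1},\qquad H(r)\ls\lambda^5r^2,\qquad|H'(r)|\ls\min\{\lambda^5|r|,\e^{-1}\}.
\end{equation}

\begin{theorem}\label{trace}
For $0\le t\le T$,
\[
X(t):=\frac1\e\iint_t\zeta\br{\nu WH(r)}\ls\Lambda^{-1/4}\A(t).
\]
\end{theorem}

\begin{proof}
Note that $X$ is finite and that $\iint_t\zeta\br{\nu r^2}\le\e X$.

\step{Step 1: Non-grazing velocities.}
Let $\Xi=\chi\nu W\zeta\,v\cdot\nabla d$. Then $|\Xi|\ls\zeta\min\{\lambda^2,W^2\}$ and
\[
v\cdot\nabla_x\Xi=-K_0\e^{-1}\zeta\chi\nu W(v\cdot\nabla d)^2+O(\lambda^2\zeta).
\]
Apply \eqref{green} to $\Xi H(r)$. By \eqref{H}, \eqref{coercive} and \eqref{initial}, the terms on $\Gamma^\pm$ and at the times $0$ and $t$ are $O(\e\lambda^7\A)$. Hence
\[
X_0:=\frac1\e\iint_t\zeta\br{\chi\nu W(v\cdot\nabla d)^2H(r)}\ls\e\lambda^7\A+\e\lambda^2X+\iint_t\br{|\Xi H'(r)\D r|}.
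\]

We insert \eqref{Dr}. In its first term use $s_*\le\e^{-1/8}+\e\tilde y_*$, where $\tilde y=y\id_{s>\e^{-1/8}}$. With $|H'|\ls\lambda^5|r|$, the part $\e^{-1/8}$ contributes at most
\[
C\lambda^7\e^{-1/8}\iint_t\zeta\nm{q}_\mu\br{\nu r^2}^{1/2}\ls\lambda^7\e^{3/8}(\A X)^{1/2}.
\]
For the part $\e\tilde y_*$ no power of $\lambda$ may be lost, so we use $\e|H'|\ls1$ and $|\Xi|\ls W^2$. Since $h(G)\simeq G\log G$ for large $G$, we have $\nm{\tilde y}^2\ls\Lambda^{-1}\br{\hh}$. Also $\nm{\nu\tilde y}^2\ls N$ by Lemma \ref{moments}. This part therefore contributes at most
\[
C\iint_t\bbr{W^2|q|\tilde y_*}\ls\iint_t\nm{q}_\mu\br{\nu\tilde y^2}^{1/2}\ls\Lambda^{-1/4}\iint_t\nm{q}_\mu N^{1/2}\ls\Lambda^{-1/4}\A .
\]
The term $G^a\D\varphi^I$ and the first part of $f_1$ contribute at most
\[
C\lambda^{10}\iint_t\zeta\nm{r}N^{1/2}\ls\lambda^{10}\e^{1/2}(\A X)^{1/2}.
\]
The last two parts of $f_1$ contribute $O(\e\lambda^2\A)$, by $|H'|\ls\e^{-1}$. Altogether,
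\begin{equation}\label{X0}
X_0\ls\Lambda^{-1/4}(\A+X).
\end{equation}

\step{Step 2: Grazing velocities.}
For every collision,
\begin{equation}\label{three}
|r|\ls|r_*|+|r'|+|r'_*|+\e|q|.
\end{equation}
Indeed, if one of $G_*,G',G'_*$ lies outside $[\frac12,2]$, then the right side is $\gtrsim\e^{-1}$. Otherwise \eqref{q} gives
\[
(s-s^a)s_*=-s^a(s_*-s^a_*)+\big(s's'_*-(s^a)'(s^a)'_*\big)-\tfrac12\e^2q .
\]
Here $|s-s^a|\ls\e|r|$ at the three other velocities. At $v$ we have $\e|r|\ls|s-s^a|$, because $s\mapsto\beta(s^2)$ is Lipschitz. This proves \eqref{three}.

Fix $x$ with $d<d_0$ and let $e=\nabla d$. Let $Z$ be the set of collisions on which $|v_*\cdot e|$, $|v'\cdot e|$ and $|v'_*\cdot e|$ are all at least $c_0$. Under the measure $|(v-v_*)\cdot\omega|\ud\omega$, each of $v'$ and $v_*'$ is uniformly distributed on the sphere with diameter $[v,v_*]$, with total mass $2\pi|v-v_*|$. A slab of width $2c_0$ therefore has mass $O(c_0)$. Also $\int_*\id_{|v_*\cdot e|<c_0}\ls c_0\nu$. So we can fix $c_0>0$ such that $\int_*\id_Z\ge\nu/2$ for all $v$.

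Apply $H$ to \eqref{three}, multiply by $\chi W\id_Z$ and integrate. Using $W\le WW_*$ and the collision symmetries, we get
\[
\br{\chi\nu WH(r)}\ls\br{\nu W\id_{|v\cdot e|\ge c_0}H(r)}+\lambda^6\e^2\nm{q}_\mu^2 .
\]
Since $H(r)\ls\e^{-2}$, the tails and the region $d\ge d_0$ contribute $O(\e)$ to $X$. Hence $X\ls X_0+\e\lambda^6\A$. Insert \eqref{X0} and absorb $\Lambda^{-1/4}X$.
\end{proof}

\subsection{Modulated Entropy Inequality}

The errors in this subsection are measured by
\begin{align*}
\ee&=\e^{-1}|\delta\varphi|\,\Sigma(r^2+\lambda|r|)+\lambda^3|\delta\varphi|+\e^{1/2}q^2,\\
\mathcal{E}&=\e^{-1}\zeta\big(\br{\nu WH(r)}+\lambda^{-1}\big)+\e^{1/4}\big(N+\nm{q}_\mu^2\big).
\end{align*}
By \eqref{dphi}, \eqref{tail}, \eqref{Dphi}, \eqref{H} and Theorem \ref{trace},
\begin{equation}\label{errors}
\bbr{\ee}+\br{|r|(|\RR_1|+|\RR_2|)}\ls\mathcal{E},\qquad\iint_t\mathcal{E}\ls\Lambda^{-1/4}\A(t).
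\end{equation}

Let $\G=\{\max(G,G_*,G',G'_*)\le2\}$. This set is invariant under the collision symmetries, and $\beta'(G)=1$ on it. By \eqref{elementary},
\begin{equation}\label{bad}
\id_{\G^c}\ls\min\{\e\Sigma|r|,\ \e^2\Sigma r^2\}.
\end{equation}

\begin{lemma}\label{bad lemma}
We have
\[
\mathcal{B}:=\e^{-3}\bbr{\id_{\G^c}\chi W\beta'(G)|J|}\ls\nm{q}_\mu N^{1/4}\nm{y}^{1/2}+\mathcal{E}.
\]
\end{lemma}

\begin{proof}
We have $\beta'(G)|J|\ls p^2+|p|s_*$. By \eqref{q} and \eqref{bad},
\[
\e^{-3}\lambda\id_{\G^c}p^2\ls\e\lambda|\delta\varphi|^2\Sigma r^2+\e\lambda q^2\ls\ee .
\]
Let $\tilde z=|z|\id_{G>2}$. Distinguishing $G_*>2$ from $G_*\le2$, we find $\id_{\G^c}s_*\ls\e(y_*+\Sigma\tilde z)$. It remains to integrate
\[
\chi W\big(|q|+\e^{-1}|\delta\varphi|\big)\big(y_*+\Sigma\tilde z\big).
\]

For the part containing $q$, Cauchy--Schwarz and $W\le WW_*$ give the bound $C\nm{q}_\mu\br{\nu y^2+\nu W^2\tilde z^2}^{1/2}$. Since $\tilde z\ls y$, Lemma \ref{moments} gives $\br{\nu y^2+\nu W^2\tilde z^2}\ls N^{1/2}\nm{y}$.

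For the part containing $\delta\varphi$, we use $\tilde z\ls\e r^2$ and $y\ls\e^{1/2}r^2+\e^{3/2}y^2$. The second inequality follows by separating $s\le\e^{-1/2}$ from $s>\e^{-1/2}$. This part is thus $O(\ee+\e^{1/2}\lambda^2y_*^2)$, and its integral is $O(\mathcal{E})$.
\end{proof}

\begin{theorem}\label{modulated}
For $0\le t\le T$,
\begin{align*}
&E(t)+\frac1\e\int_0^t\!\!\int_{\Gamma^+}\hh\ud\gamma+\iint_t\Big(\tfrac14\nm{q}_\mu^2+\e^{-1}\br{\chi r\D\varphi^I}\Big)\\
&\qquad\le E(0)+I_-+C\iint_t\nm{q}_\mu N^{1/4}\nm{y}^{1/2}+C\Lambda^{-1/4}\A(t).
\end{align*}
\end{theorem}

\begin{proof}
\step{Step 1: The entropy balance.}
The function $f=h(G)-\e^2\hh=\e\varphi\beta(G)-G^a+1+\e\varphi$ is bounded and vanishes where $\chi=0$. By \eqref{renormalized},
\[
\D f=\varphi\beta'(G)\int_*J+\e^2r\D\varphi .
\]
Divide \eqref{green} for $f$ by $\e$, subtract it from \eqref{entropy}, and divide by $\e^2$. Using \eqref{Dphi} and $\mathscr{D}(G)\ge\nm{p}_\mu^2$, we obtain
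\[
E(t)+\frac1\e\int_0^t\!\!\int_{\Gamma^+}\hh\ud\gamma+\iint_t\Big(\mathcal{Q}+\e^{-1}\br{\chi r\D\varphi^I}+\br{r(\RR_1+\RR_2)}\Big)\le E(0)+I_-,
\]
where
\[
\mathcal{Q}=\e^{-4}\nm{p}_\mu^2+\e^{-3}\bbr{\varphi\beta'(G)J}-\e^{-2}\br{rL\varphi}.
\]
Symmetrize the second term on $\G$ and apply \eqref{form} to the third. This gives $\mathcal{Q}\ge\bbr{I}-C\mathcal{B}$ with
\[
I=\e^{-4}p^2-\tfrac14\e^{-3}\id_\G\,\delta\varphi\,J-\tfrac14\e^{-2}\delta\varphi\,\delta r .
\]
By \eqref{errors} and Lemma \ref{bad lemma}, it suffices to prove the pointwise bound $I\ge\frac14q^2-C\ee$. We shall use
\begin{equation}\label{mixed}
|\delta\varphi||q|\Sigma|r|\ls\e^{1/2}q^2+\e^{-1/2}\lambda|\delta\varphi|\Sigma r^2\ls\ee .
\end{equation}

\step{Step 2: Collisions outside $\G$.}
By \eqref{q}, $\e^{-4}p^2\ge\frac14q^2-C\e^{-1}|\delta\varphi||q|$. Also $|\delta r|\ls\e^{-1}$. Thus \eqref{bad} gives
\[
I\ge\tfrac14q^2-C|\delta\varphi||q|\Sigma|r|-C\e^{-1}|\delta\varphi|\Sigma r^2\ge\tfrac14q^2-C\ee .
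\]

\step{Step 3: Collisions in $\G$.}
Here $G=G^a+\e r$ at all four velocities, and $G^a=1+O(\e\lambda)$. Hence
\[
\e\,\delta r=J-J^a+O\big(\e^2\Sigma(r^2+\lambda|r|)\big),\qquad\varsigma=\varsigma^a+O(\e\Sigma|r|).
\]
Since $J=\e\varsigma(\ell+\e q)$ and $J^a=\e\varsigma^a\ell$, it follows that
\[
I=\e^{-2}\Big(\tfrac14(\ell+\e q)^2-\tfrac12\varsigma\,\delta\varphi\,(\ell+\e q)+\tfrac14\varsigma^a\delta\varphi\,\ell\Big)+O(\ee).
\]
By \eqref{ell}, both $\varsigma\,\delta\varphi$ and $\varsigma^a\delta\varphi$ equal $\ell+O(\e^2|\delta\varphi|^3+\e|\delta\varphi|\Sigma|r|)$. If both are replaced by $\ell$, the bracket becomes exactly $\frac14\e^2q^2$. The replacement changes $I$ by at most
\[
C\big(|\delta\varphi|^3+\e^{-1}|\delta\varphi|\Sigma|r|\big)\big(|\delta\varphi|+\e|q|\big).
\]
This is $O(\ee)$, by $|\delta\varphi|\ls\lambda$ and \eqref{mixed}.
\end{proof}

\begin{theorem}\label{apriori}
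We have $\A(T)\ls1$, $\iint N\ls1$ and $X(T)\ls\Lambda^{-1/4}$.
\end{theorem}

\begin{proof}
Let $A_I=v\cdot\nabla_x\varphi^I$, a linear combination of components of $A$ and $B$ with bounded coefficients. By \eqref{elementary},
\begin{equation}\label{interior}
\e^{-1}\br{\chi r\D\varphi^I}=\br{\chi r\p_t\varphi^I}+\e^{-1}\br{\chi(z-\varphi)A_I}-\tfrac12\br{\varphi^2A_I}+O(\e).
\end{equation}
This is $O(N)$ by Lemma \ref{flux}. Since $\nm{y}^2\ls N$, Theorem \ref{modulated} and \eqref{initial} give
\[
E(t)+\tfrac14\mathcal{I}(t)\le C+C\iint_t\big(N+\nm{q}_\mu N^{1/2}\big)+C\Lambda^{-1/4}\A(t).
\]
By \eqref{N} and Young's inequality, the integral term is at most $\frac18\mathcal{I}(t)+C+C\int_0^tE$. Take the supremum in time and absorb $\Lambda^{-1/4}\A(t)$. We get $\A(t)\ls1+\int_0^t\A$, and Gronwall's lemma gives the first bound. The other two follow from \eqref{N} and Theorem \ref{trace}.
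\end{proof}

\section{Strong Compactness}

Fix a sequence $\e\to0$. Write
\[
\PP g-\varphi^I=\ba\cdot\bm(v),\qquad\bm=\big(1,v,\vv\big),\qquad\ba=(\varpi_\e,w_\e,\vartheta_\e).
\]
We extend $r$ and $\ba$ by zero to $(t,x)\in\R\times\R^3$. By Theorem \ref{apriori}, $\ba$ is bounded in $L^\infty_tL^2_x$. By \eqref{elementary}, Lemma \ref{moments} and $\nm{\varphi-\varphi^I}\ls\zeta+\e$,
\begin{equation}\label{close}
\br{W|z-\PP g|}+\br{W|r-\ba\cdot\bm|}\ls\e N .
\end{equation}

In \eqref{Dr} we have $|\beta'(G)ss_*-1|\ls\e(|z|+|g_*|)$ and $\chi|G^a\D\varphi^I-v\cdot\nabla_x\varphi^I|\ls\e\lambda^2$. Moreover, $\iint\zeta N^{1/2}\ls\e^{1/2}$. Thus, in $(0,T)\times\Omega$,
\begin{equation}\label{limit equation}
\chi\D r=\chi\Big(\int_*q-v\cdot\nabla_x\varphi^I\Big)+f_3,\qquad\iint\br{W|f_3|}\ls\e^{1/4}.
\end{equation}
By Theorem \ref{apriori} and \eqref{initial},
\begin{equation}\label{small trace}
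\int_0^T\!\!\!\int_{\Gamma^+\cup\Gamma^-}r^2\ud\gamma\ls\e .
\end{equation}
Since $|r|s_*\ls|r|+|g_*|$, equation \eqref{Dr} also gives
\[
\br{\chi|r\D r|}\ls N+\nm{q}_\mu^2+\lambda^3\zeta\nm{r}N^{1/2}.
\]
The integral of the last term is $O(\lambda^3(\e X)^{1/2})$.

For $k=1,2$, the distribution $\D(\chi r^k)$ on $\R\times\R^3\times\R^3$ is a measure. It consists of the interior part, the traces on $\Gamma^\pm$, and $\e$ times the values at $t=0$ and $t=T$. By the preceding bounds, its total variation against $M$ is $O(1)$. Consequently, for $\tau>0$,
\begin{equation}\label{translate}
\int_{\R\times\R^3}\big\langle\chi|r^k(t+\e\tau,x+\tau v,v)-r^k(t,x,v)|\big\rangle\ud x\ud t\ls\tau,\qquad k=1,2 .
\end{equation}

\subsection{Equi-Integrability and Compactness in Space}

\begin{lemma}\label{equi}
The sequence $\nm{g}^2$ is equi-integrable on $(0,T)\times\Omega$.
\end{lemma}

\begin{proof}
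Let $\mathcal{O}\subset(0,T)\times\Omega$ have measure at most $\kappa<1$. The times at which the section of $\mathcal{O}$ has measure larger than $\kappa^{1/2}$ form a set of measure at most $\kappa^{1/2}$. They contribute $O(\kappa^{1/2})$ to $\int_{\mathcal{O}}\nm{r}^2$, since $E$ is bounded. We remove these times from $\mathcal{O}$.

By \eqref{translate} and a change of variables,
\[
\int_{\mathcal{O}}\br{\chi r^2}\ls\tau+\iint\br{\id_{\mathcal{O}}(t+\e\tau,x+\tau v)\,r^2(t,x,v)}.
\]
For fixed $(t,x)$, the indicator is supported on a set of velocities of measure at most $\tau^{-3}\kappa^{1/2}$. By Lemma \ref{moments}, the last integral is $O((\tau^{-3}\kappa^{1/2})^{1/4})$. Taking $\tau=\kappa^{1/14}$ and adding the tail, we obtain $\int_{\mathcal{O}}\nm{r}^2\ls\kappa^{1/14}+\e$.

Finally, for every $R\ge3$ we have $g^2\ls Rr^2+W^2+\hh/\log R$. This follows by considering $G\le2$, $2<G\le R$ and $G>R$. Choose $R$ large, and then $\kappa$ and $\e$ small.
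\end{proof}

\begin{lemma}\label{space}
We have $\lim_{x_1\to0}\limsup_{\e\to0}\nm{\ba(\cdot,\cdot+x_1)-\ba}_{L^2(\R\times\R^3)}=0$.
\end{lemma}

\begin{proof}
Choose $\bm^*\in C^\infty_c(\R^3;\R^5)$ with $\int\bm^*\otimes\bm\ud v=I$. Apply \eqref{close}, then \eqref{translate}, then \eqref{close} again. This gives
\[
\ba(t,x)=\int\bm^*(v)\,\big(\bm(v)\cdot\ba(t+\e\tau,x+\tau v)\big)\ud v+O(\tau+\e)\quad\text{in}\ \ L^1(\R\times\R^3).
\]
The integral is the convolution in $x$ of $\ba(t+\e\tau)$ with a smooth, compactly supported kernel that depends only on $\tau$. Hence
\[
\nm{\ba(\cdot,\cdot+x_1)-\ba}_{L^1}\ls\tau+\e+C(\tau)|x_1|.
\]
This proves the statement in $L^1$, and Lemma \ref{equi} upgrades it to $L^2$.
\end{proof}

\subsection{Acoustic Waves}

\begin{lemma}\label{acoustic}
For every $\psi\in C_c^\infty(\R^3)$, both $\int_\Omega\varpi_\e\psi$ and $\int_\Omega w_\e\cdot\nabla\psi$ tend to zero in $L^2(0,T)$.
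\end{lemma}

\begin{proof}
Let $Y(\tau,x)$ solve $\p_\tau^2Y=\frac53\Delta Y$ in $\R^3$ with arbitrary Cauchy data in $C_c^\infty(\R^3)$. By the strong Huygens principle, there is $\tau_1$ such that $Y$ vanishes near $\overline\Omega$ for $\tau\ge\tau_1$. The function $\xi=v\cdot\nabla Y-\frac15|v|^2\p_\tau Y$ takes values in $\ker L$ and satisfies
\[
(\p_\tau+v\cdot\nabla_x)\xi=A:\nabla^2Y-\tfrac25B\cdot\nabla\p_\tau Y\ \perp\ \ker L .
\]
Apply \eqref{green} on $(t,t+\e\tau_1)$ to $\chi r(t',x,v)\,\xi((t'-t)/\e,x,v)$. We have $\bbr{\xi q}=0$ by symmetry, and $\br{\xi\,v\cdot\nabla_x\varphi^I}=0$. Therefore \eqref{close}, \eqref{limit equation} and \eqref{tail} give
\[
\Big|\int_\Omega\br{\chi r(t)\xi(0)}\Big|\ls\frac1\e\int_t^{t+\e\tau_1}m_\e\ud t',\qquad m_\e=\int_\Omega\big(\e N+\br{W|f_3|}\big)+\int_{\Gamma^+\cup\Gamma^-}W|r|\ud\gamma .
\]
By \eqref{limit equation} and \eqref{small trace}, $\int_0^Tm_\e\ls\e^{1/4}$. So the left side is $O(\e^{1/4})$ in $L^1(0,T-\e\tau_1)$.

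By \eqref{close}, the same holds for
\[
\int_\Omega\br{(\ba(t)\cdot\bm)\xi(0)}=\int_\Omega\big(w_\e(t)\cdot\nabla Y(0)-\tfrac35\varpi_\e(t)\p_\tau Y(0)\big).
\]
This function is bounded in $L^\infty(0,T)$, so it tends to zero in $L^2(0,T)$.
\end{proof}

\subsection{Conservation Laws and Compactness in Time}

Let $\xi=\Psi\cdot v+\psi\vv$ be smooth and compactly supported in $x\in\Omega$, with $\nabla\cdot\Psi=0$. Then $v\cdot\nabla_x\xi=A:\nabla\Psi+B\cdot\nabla\psi$. By \eqref{renormalized},
\[
\frac{\mathrm{d}}{\mathrm{d}t}\int_\Omega\br{\chi z\xi}=\int_\Omega\Big(\br{\chi z\p_t\xi}+\e^{-1}\br{\chi z\,v\cdot\nabla_x\xi}+\e^{-3}\bbr{\chi\xi\beta'(G)J}\Big).
\]
On $\G$ we symmetrize the last term. There $|J|\le4$, and $\delta(\chi\xi)$ is supported in $\T$, so this part is a tail. The part outside $\G$ is $O(\mathcal{B})$. On the support of $\xi$ the function $\zeta$ is exponentially small, so $\e^{-1}\br{\varphi\,v\cdot\nabla_x\xi}=O(\e)$. Hence
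\begin{equation}\label{conservation}
\frac{\mathrm{d}}{\mathrm{d}t}\int_\Omega\br{\chi z\xi}=\int_\Omega\Big(\br{\chi z\p_t\xi}+\e^{-1}\br{\chi(z-\varphi)\,v\cdot\nabla_x\xi}+O(\mathcal{B}+\e)\Big).
\end{equation}

\begin{theorem}\label{strong}
Along a subsequence, $g\to\bar g=\varphi^I+w\cdot v+\vartheta\vv$ strongly in $L^2(M\ud v\ud x\ud t)$. Here $w,\vartheta\in L^\infty(0,T;L^2(\Omega))$, and the extension of $w$ by zero is divergence free in $\R^3$. Moreover, $\iint\nm{y}^2\to0$ and $\iint\mathcal{B}\to0$.
\end{theorem}

\begin{proof}
Take $\xi$ independent of $t$ in \eqref{conservation}. By Lemmas \ref{flux} and \ref{bad lemma} and Theorem \ref{apriori}, $\int_\Omega\br{\chi z\xi}$ is bounded in $W^{1,1}(0,T)$. By \eqref{close} and the $L^\infty_tL^2_x$ bound on $\ba$, the sequence
\[
\int_\Omega\big(w_\e\cdot\Psi+(\tfrac52\vartheta_\e-\varpi_\e)\psi\big)
\]
is then relatively compact in $L^2(0,T)$.

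By the Helmholtz decomposition, sums of divergence-free test fields in $\Omega$ and gradients of functions in $C_c^\infty(\R^3)$ are dense in $L^2(\Omega;\R^3)$. Together with Lemma \ref{acoustic}, this shows that $\int_\Omega\ba\cdot\mathbf{c}$ is relatively compact in $L^2(0,T)$ for every $\mathbf{c}\in L^2(\Omega;\R^5)$.

Pass to a subsequence along which $\ba$ converges weakly. By dominated convergence, every spatial mollification of $\ba$ converges strongly in $L^2$. By Lemma \ref{space}, so does $\ba$. By Lemma \ref{acoustic}, the limit has the form $(0,w,\vartheta)$ with $\nabla\cdot w=0$ in $\R^3$.

Next, $\nm{g-\PP g}\to0$ in $L^1_{t,x}$ by Lemma \ref{moments}, and hence in $L^2_{t,x}$ by Lemma \ref{equi}. Thus $g\to\bar g$. Since $y\ls|g|\id_{G>2}$ and $\iint\br{\id_{G>2}}\ls\e^2$, we get $\iint\nm{y}^2\to0$. Finally, H\"older's inequality gives
\begin{equation}\label{vanish}
\iint\nm{q}_\mu N^{1/4}\nm{y}^{1/2}\ls\Big(\iint\nm{y}^2\Big)^{1/4}\to0 .
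\end{equation}
So $\iint\mathcal{B}\to0$, by Lemma \ref{bad lemma} and \eqref{errors}.
\end{proof}

\section{Hydrodynamic Limit}

After a further extraction, we may assume that $g\to\bar g$ almost everywhere and that $g(0)\rightharpoonup g^0$ weakly in $L^2$. We may also assume that $q\rightharpoonup\bar q$ weakly in $L^2$, where $\bar q$ has the same symmetries as $q$. By \eqref{elementary}, $z\to\bar g$ and $r\to\bar r:=w\cdot v+\vartheta\vv$ strongly in $L^2$, and $z(0)\rightharpoonup g^0$. We put $u=U+w$ and $\theta=\Theta+\vartheta$.

\subsection{Analysis of Boundary Condition}

\begin{lemma}\label{dirichlet}
We have $w,\vartheta\in L^2(0,T;H^1_0(\Omega))$ and
\begin{equation}\label{qbar}
\int_*\bar q=v\cdot\nabla_x\bar g=A:\nabla u+B\cdot\nabla\theta .
\end{equation}
\end{lemma}

\begin{proof}
We pass to the limit in \eqref{limit equation} for the extension of $r$ by zero. The boundary terms vanish by \eqref{small trace}. In the sense of distributions on $(0,T)\times\R^3\times\R^3$, we get
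\[
A:\nabla w+B\cdot\nabla\vartheta=v\cdot\nabla_x\bar r=\id_\Omega\Big(\int_*\bar q-v\cdot\nabla_x\varphi^I\Big),
\]
where we used $\nabla\cdot w=0$. The right side is square integrable on bounded sets of velocities.

The five independent components of $A$ and the three components of $B$ are linearly independent on any ball. Hence $\nabla w+(\nabla w)^T$ and $\nabla\vartheta$ belong to $L^2((0,T)\times\R^3)$. By Korn's inequality in $\R^3$, $w$ and $\vartheta$ belong to $L^2(0,T;H^1(\R^3))$. They vanish outside $\Omega$, so their traces on $\p\Omega$ are zero.
\end{proof}

\subsection{Analysis of Fluxes and Dissipation}

\begin{lemma}\label{fluxes}
Weakly in $L^1((0,T)\times\Omega)$,
\begin{align*}
\e^{-1}\br{\chi(z-\varphi)A}&\rightharpoonup u\otimes u-\tfrac13|u|^2I-\gamma_1\big(\nabla u+(\nabla u)^T\big),\\
\e^{-1}\br{\chi(z-\varphi)B}&\rightharpoonup\tfrac52\big(\theta u-\gamma_2\nabla\theta\big).
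\end{align*}
Moreover,
\begin{equation}\label{dissipation}
\tfrac14\nm{\bar q}_\mu^2\ge\gamma_1\big(\nabla u+(\nabla u)^T\big):\nabla u+\tfrac52\gamma_2|\nabla\theta|^2 .
\end{equation}
\end{lemma}

\begin{proof}
\step{Step 1: The quadratic term.}
We use Lemma \ref{flux}. By \eqref{bilinear}, $\bbr{gg_*\delta\hat A_0}\to\bbr{\bar g\bar g_*\delta\hat A_0}$ in $L^1$. Since $(\bar g+\bar g_*)^2$ is invariant under collisions, this limit equals $-\bbr{\bar g^2\delta\hat A_0}=\br{\bar g^2A_0}$.

For $G\le2$ we have $z-g=\e g^2/4$. With \eqref{elementary} and Lemma \ref{moments} this gives
\[
\e^{-1}\br{(z-g)A_0}=\tfrac14\br{\id_{G\le2}\,g^2A_0}+O\big(\nm{y}N^{1/2}\big).
\]
The functions $\id_{G\le2}\,g^2\ls z^2$ converge to $\bar g^2$ in $L^1$. By Lemma \ref{moments}, they are bounded in $L^1$ with the weight $\ue^{|v|^2/16}$. They therefore converge with any polynomial weight, and $\mathcal{N}\to\frac12\br{\bar g^2A_0}$ in $L^1$. A computation of Gaussian moments gives
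\begin{equation}\label{gauss}
\tfrac12\br{\bar g^2A}=u\otimes u-\tfrac13|u|^2I,\qquad\tfrac12\br{\bar g^2B}=\tfrac52\theta u .
\end{equation}

\step{Step 2: The linear term.}
By symmetry and \eqref{qbar},
\[
\tfrac14\bbr{q\,\delta\hat A_0}\rightharpoonup-\bbr{\bar q\hat A_0}=-\br{\hat A_0\,v\cdot\nabla_x\bar g}.
\]
Let $\hat A=L^{-1}A$ and $\hat B=L^{-1}B$. By rotation invariance and parity, $\br{\hat A_{ij}B_k}=\br{\hat B_kA_{ij}}=0$ and
\[
\br{\hat A_{ij}A_{kl}}=\gamma_1\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad\br{\hat B_iB_j}=\tfrac52\gamma_2\delta_{ij}.
\]
This proves the two limits.

\step{Step 3: The dissipation.}
Let $\psi=L^{-1}(v\cdot\nabla_x\bar g)$. By \eqref{qbar} and \eqref{form},
\[
\br{\psi L\psi}=-\tfrac14\bbr{\bar q\,\delta\psi}\le\tfrac12\nm{\bar q}_\mu\br{\psi L\psi}^{1/2}.
\]
By Step 2, $\br{\psi L\psi}$ is the right side of \eqref{dissipation}.
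\end{proof}

\subsection{Proof of Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
\step{Step 1: Interior limit.}
Theorem \ref{strong} gives the convergence of $g_\e$. We have $f_\e=g+\e g^2/4$, and $\iint\br{(1+|v|^2)g^2}\ls1$ by Lemma \ref{moments}. This gives the convergence of $f_\e$. Lemma \ref{dirichlet} gives the regularity and the boundary values of $(u,\theta)$.

Integrate \eqref{conservation} in time with $\xi$ as in \eqref{test}. Pass to the limit using Lemma \ref{fluxes} and $\iint\mathcal{B}\to0$. We have
\[
\br{\bar g\,\p_t\xi}=u\cdot\p_t\Psi+(\tfrac52\theta-P)\p_t\psi,\qquad\int_\Omega(\nabla u)^T:\nabla\Psi=0 .
\]
This yields \eqref{weak} and proves (i).

\step{Step 2: Boundary layer.}
Every sequence has a subsequence to which Theorem \ref{strong} applies. Hence $\iint\nm{y}^2\to0$ for the whole family. Since $|f_\e-\varphi|\ls|r|+\e y^2+\e W^2$, Theorem \ref{apriori} gives
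\[
\frac1\e\iint\zeta\br{|f_\e-\varphi|}\ls X(T)^{1/2}+\iint\nm{y}^2+\e\to0 .
\]
On $\{d<R\e\}$ we have $\zeta\ge\ue^{-K_0R}$. There, by \eqref{compare} and \eqref{tail}, $\br{|\varphi-g_b(t,\hat x)-\Phi^\sharp|}\le C(R)\e\lambda$. The change of variables $x=x_0-\e\eta n$ gives \eqref{profile}.

On $\Gamma^+$ we have
\[
|g-\varphi|^2\ls\e^{-2}|s-s^a|^2+\e^2W^4\ls\hh+\e^2W^4 .
\]
Since $2\sigma-1<1$, \eqref{compare} and the Gaussian decay of $M$ give $\nm{\varphi-g_b-\Phi|_{\eta=0}}_{L^2((0,T)\times\Gamma^+)}\ls\e\lambda$. Thus \eqref{outflow} follows from $\mathcal{I}(T)\ls1$. This proves (ii).

\step{Step 3: Energy inequality.}
Sections 3--5 apply to any lift, and the limit $\bar g$ does not depend on the lift. So we may fix the lift in \eqref{leray} and extract further subsequences.

Under the hypotheses of (iii), $I_-\to0$ by \eqref{initial}. Since $\varphi(0)\to\varphi^I(0)$ strongly in $L^2$,
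\[
E(0)=\int_\Omega\big\langle\e^{-2}h(G^0_\e)-\varphi z+\tfrac12\varphi^2\big\rangle\Big|_{t=0}+O(\e)\to\frac12\int_\Omega\nm{g^0-\varphi^I(0)}^2 .
\]
This limit is the right side of \eqref{leray}. We also have $0\le\hh\to\frac12\bar r^2$ almost everywhere. By Fatou's lemma, for almost every $t$,
\[
\liminf_{\e\to0}E(t)\ge\int_\Omega\big(\tfrac12|w|^2+\tfrac54\vartheta^2\big)(t).
\]
By Lemma \ref{fluxes}, and by \eqref{gauss} applied to $\varphi^I$, the expression \eqref{interior} converges weakly in $L^1$ to
\begin{align*}
&w\cdot\p_tU+\tfrac52\vartheta\p_t\Theta-P'\vartheta+(u\otimes u-U\otimes U):\nabla U+\tfrac52(\theta u-\Theta U)\cdot\nabla\Theta\\
&\qquad-\gamma_1\big(\nabla u+(\nabla u)^T\big):\nabla U-\tfrac52\gamma_2\nabla\theta\cdot\nabla\Theta .
\end{align*}
Since $w\in H^1_0$ and $\nabla\cdot w=\nabla\cdot u=0$,
\begin{gather*}
\int_\Omega(u\otimes u-U\otimes U):\nabla U=\int_\Omega w\cdot(u\cdot\nabla U),\qquad\int_\Omega(\nabla u)^T:\nabla w=0,\\
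\int_\Omega(\theta u-\Theta U)\cdot\nabla\Theta=\int_\Omega\vartheta\,u\cdot\nabla\Theta .
\end{gather*}
Now pass to the limit in Theorem \ref{modulated}. Its last two terms vanish, by \eqref{vanish} and Theorem \ref{apriori}. Weak lower semicontinuity of the norm of $q$ and \eqref{dissipation} then give \eqref{leray}.

\step{Step 4: Weak-strong uniqueness.}
Let $(U,\Theta)$ be a $C^2$ solution of \eqref{nsf} with initial value $(u^0,\theta^0)$, and use it as the lift. Test its equations with $(w,\frac52\vartheta)$ and subtract the result from \eqref{leray}. We obtain
\[
\int_\Omega\big(\tfrac12|w|^2+\tfrac54\vartheta^2\big)(t)+\iint_t\big(\gamma_1|\nabla w|^2+\tfrac52\gamma_2|\nabla\vartheta|^2\big)\le-\iint_t\big(w\cdot(w\cdot\nabla U)+\tfrac52\vartheta\,w\cdot\nabla\Theta\big).
\]
Gronwall's lemma gives $w=0$ and $\vartheta=0$. This proves (iii).
\end{proof}

\begin{remark}\label{production}
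By \eqref{q}, $\e^{-3}\nm{p}_\mu^2=\frac1{4\e}\nm{\ell+\e q}_\mu^2$. Theorem \ref{apriori}, \eqref{ell} and Lemma \ref{layer lemma} therefore give
\[
\liminf_{\e\to0}\,\e^{-3}\iint\mathscr{D}(G_\e)\ge\int_0^T\!\!\!\int_{\p\Omega}\int_0^\infty\br{\Phi L\Phi}\ud\eta\ud S\ud t .
\]
The right side is positive unless $\Phi\equiv0$. So whenever a layer is present, the bound $\iint\mathscr{D}(G_\e)=O(\e^4)$ on which \cite{BGL,GS04,GS09,JZ} rest is false.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCN} C. Bardos, R. E. Caflisch and B. Nicolaenko, \emph{The Milne and Kramers problems for the Boltzmann equation of a hard sphere gas}, Comm. Pure Appl. Math. 39 (1986), 323--352.

\bibitem{BGL} C. Bardos, F. Golse and C. D. Levermore, \emph{Fluid dynamic limits of kinetic equations II}, Comm. Pure Appl. Math. 46 (1993), 667--753.

\bibitem{BLP} A. Bensoussan, J.-L. Lions and G. C. Papanicolaou, \emph{Boundary layers and homogenization of transport processes}, Publ. RIMS 15 (1979), 53--157.

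\bibitem{BGS} T. Bodineau, I. Gallagher and L. Saint-Raymond, \emph{A microscopic view on the Fourier law}, arXiv:1912.03947.

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{DV} E. Dematt\`e and J. J. L. Vel\'azquez, \emph{On the diffusion approximation of the stationary radiative transfer equation with absorption and emission}, arXiv:2309.11437.

\bibitem{DG} B. Desjardins and E. Grenier, \emph{Low Mach number limit of viscous compressible flows in the whole space}, Proc. Roy. Soc. London A 455 (1999), 2271--2279.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989), 321--366.

\bibitem{GP} F. Golse and F. Poupaud, \emph{Stationary solutions of the linearized Boltzmann equation in a half-space}, Math. Methods Appl. Sci. 11 (1989), 483--502.

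\bibitem{GS02} F. Golse and L. Saint-Raymond, \emph{Velocity averaging in $L^1$ for the transport equation}, C. R. Math. Acad. Sci. Paris 334 (2002), 557--562.

\bibitem{GS04} F. Golse and L. Saint-Raymond, \emph{The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels}, Invent. Math. 155 (2004), 81--161.

\bibitem{GS09} F. Golse and L. Saint-Raymond, \emph{The incompressible Navier--Stokes limit of the Boltzmann equation for hard cutoff potentials}, J. Math. Pures Appl. 91 (2009), 508--552.

\bibitem{GW} Y. Guo and L. Wu, \emph{$L^2$ diffusive expansion for neutron transport equation}, arXiv:2301.11996.

\bibitem{JM} N. Jiang and N. Masmoudi, \emph{Boundary layers and incompressible Navier--Stokes--Fourier limit of the Boltzmann equation in bounded domain I}, Comm. Pure Appl. Math. 70 (2017), 90--171.

\bibitem{JZ} N. Jiang and X. Zhang, \emph{The Boltzmann equation with incoming boundary condition: global solutions and Navier--Stokes limit}, SIAM J. Math. Anal. 51 (2019); arXiv:1701.04144.

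\bibitem{LM} C. D. Levermore and N. Masmoudi, \emph{From the Boltzmann equation to an incompressible Navier--Stokes--Fourier system}, Arch. Ration. Mech. Anal. 196 (2010), 753--809.

\bibitem{MS} N. Masmoudi and L. Saint-Raymond, \emph{From the Boltzmann equation to the Stokes--Fourier system in a bounded domain}, Comm. Pure Appl. Math. 56 (2003), 1263--1293.

\bibitem{Mi} S. Mischler, \emph{Kinetic equations with Maxwell boundary conditions}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 719--760.

\bibitem{OW} Z. Ouyang and L. Wu, \emph{Diffusive limit of the Boltzmann equation in bounded domains}, arXiv:2304.01129.

\bibitem{OW2} Z. Ouyang and L. Wu, \emph{Kinetic wedge layers and diffusive limit of neutron transport in polygonal domains}, arXiv:2609.00698.

\bibitem{SR} L. Saint-Raymond, \emph{Hydrodynamic Limits of the Boltzmann Equation}, Lecture Notes in Math. 1971, Springer, 2009.

\bibitem{Sone} Y. Sone, \emph{Molecular Gas Dynamics}, Birkh\"auser, 2007.

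\bibitem{Wu16} L. Wu, \emph{Hydrodynamic limit with geometric correction of stationary Boltzmann equation}, J. Differential Equations 260 (2016); arXiv:1409.3945.

\bibitem{Wu} L. Wu, \emph{Boundary layer of transport equation with in-flow boundary}, Arch. Ration. Mech. Anal. 235 (2020).

\bibitem{WG} L. Wu and Y. Guo, \emph{Geometric correction for diffusive expansion of steady neutron transport equation}, Comm. Math. Phys. 336 (2015), 1473--1553.

\bibitem{Yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991), 63--80.

\end{thebibliography}

\end{document}
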